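# The spectrum of the Dirichlet p-Laplacian need not be discrete

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N\ge2$ and every $p\in(1,\infty)\setminus\{2\}$ we construct a bounded domain in $\mathbb R^N$ on which the Dirichlet $p$-Laplacian has infinitely many eigenvalues in a bounded interval.

## 1. Introduction

The spectrum of the $p$-Laplacian on a bounded domain $\Omega\subset\mathbb R^N$ is the set of $\lambda$ for which
$$-\operatorname{div}(|\nabla v|^{p-2}\nabla v)=\lambda|v|^{p-2}v,\qquad v\in W_0^{1,p}(\Omega),\tag{1.1}$$
has a nonzero weak solution. It is discrete if $p=2$ or $N=1$.

Mihăilescu and Rădulescu [MR] showed that variable exponents can destroy discreteness. Their argument rests on the loss of homogeneity. Whether discreteness survives for the homogeneous problem (1.1) is an old question. It goes back to the programme of Fučík, Nečas, Souček and Souček [FNSS], is asked by Lindqvist [L2], and is recorded as open in [B].

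The closest known results are the following.

- The first eigenvalue is simple and isolated (Anane [A], Lindqvist [L1]).
- With a weight or a potential, and periodic or Neumann conditions, there can be arbitrarily many eigenvalues outside the Ljusternik–Schnirelmann sequence (Binding–Rynne [BR]).
- If the right side of (1.1) has lower homogeneity than the left, the normalized spectrum of a disconnected set can be non-discrete (Brasco–Franzina [BF]).
- For (1.1) itself, Bobkov [B] found an eigenvalue outside the Ljusternik–Schnirelmann sequence, for $p>2$ close to $2$ and rectangles close to a square.
- On a finite graph the spectrum is always finite (Colbrook [C]).

We answer the question negatively in every dimension $N\ge2$ and for every $p\ne2$.

**Theorem.** *Let $N\ge2$, $1<p<\infty$ and $p\neq2$. There is a bounded connected open set $\Omega\subset\mathbb R^N$ on which (1.1) has a strictly increasing sequence of eigenvalues converging to an eigenvalue.*

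*One can take $\Omega=D\setminus K$ with $K$ compact. For $p<2$, $D$ is a ball and $K$ lies in finitely many hyperplanes. For $p>2$, $D$ is a spherical shell and $K$ lies in a concentric sphere.*

Thus the spectrum is discrete on all bounded domains of $\mathbb R^N$ if and only if $N=1$ or $p=2$. On our domains, any minimax sequence tending to infinity misses infinitely many eigenvalues. The domains are not smooth. We do not decide discreteness for smooth domains, or countability in general.

**Method.** We fix a sign-changing eigenfunction $u$ on $D$ and remove a part $K$ of its nodal set, so that $u$ remains an eigenfunction. We find a complete space of sets $K$ in which "$u$ is stable" and "$u$ is unstable" are both dense properties. Baire's theorem then forces eigenvalues to accumulate. For $p<2$ the instability comes from a zero of high order. For $p>2$ it comes from a cubic term along a null direction of the second variation.

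We use freely the Harnack inequality, the local maximum estimate and $C^{1,\alpha}$ regularity for (1.1) [Tr, Li]. We also use that $\nabla u\ne0$ almost everywhere on $\{u\ne0\}$ [Lo]. The notation $f\asymp g$ means $cg\le f\le Cg$. Symbols introduced in Sections 3 and 4 are local to those sections.

## 2. A criterion for accumulation

Let $D$ be a ball or a shell, and fix a compact group of orthogonal symmetries of $D$. Let $W$ be the space of invariant functions in $W_0^{1,p}(D)$. Let $u\in W$ be an eigenfunction with eigenvalue $\lambda$ and nodal set $\Gamma$ of measure zero. For an invariant compact set $K\subset\overline\Gamma$ put
$$X_K=W\cap W_0^{1,p}(D\setminus K),$$
so that $u\in X_K$. Write
$$R(v)=\frac{\int|\nabla v|^p}{\int|v|^p},\qquad J(v)=\frac1p\int\big(|\nabla v|^p-\lambda|v|^p\big).$$
By averaging test functions over the group, critical points of $R$ on $X_K$ are eigenfunctions on $D\setminus K$.

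We write $X_n\to X$ for Mosco convergence: each element of $X$ is a strong limit of elements of $X_n$, and weak limit points of sequences $v_n\in X_n$ lie in $X$.

**Lemma 1.** *Let $1<s\le2$, and let $\mathcal A$ be a finite union of compact smooth pieces of codimension two. Suppose that, outside any given neighbourhood of $\mathcal A$, the compact sets $K_n$ and $K$ agree for large $n$. Then $W_0^{1,s}(D\setminus K_n)\to W_0^{1,s}(D\setminus K)$.*

*Proof.* There are cutoffs $0\le\eta_i\le1$ that vanish near $\mathcal A$ and tend to $1$ in $W^{1,s}(D)$. For large $n$, multiplication by $\eta_i$ maps each of the two spaces into the other. Also $\eta_iv\to v$ for bounded $v\in W^{1,s}(D)$. Truncation reduces both assertions to bounded functions. ∎

We assume the following.

**(H1)** $\mathcal K$ is a nonempty complete metric space of sets $K$ as above, and $K_n\to K$ implies $X_{K_n}\to X_K$.

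**(H2)** $(G_t)_{t\in\mathbb R}$ is a continuous flow on $W$. Each $G_t$ is positively homogeneous, is weakly sequentially continuous, and preserves every $X_K$, $K\in\mathcal K$. The first two $t$-derivatives of $R(G_tv)$ are jointly continuous near $(0,u)$. At $(0,u)$ the first is zero and the second is negative.

**(H3)** $\ell_0,\ell_1\in W^*$ satisfy $\ell_0(u)=1$, $\ell_1(u)=0$ and $\partial_t\ell_1(G_tu)|_{t=0}\ne0$.

Put $Y=\ker\ell_0\cap\ker\ell_1$.

- Call $K$ **stable** if $J(u+w)>0$ for all small nonzero $w\in X_K\cap Y$.
- Call $K$ **unstable** if, for every small $\tau>0$, the arc $(G_tu)_{|t|\le\tau}$ is a uniform limit of continuous arcs in $X_K\cap\{J<0\}$.

**Proposition 2.** *Suppose that the stable sets and the unstable sets are both dense in $\mathcal K$. Then, for a residual set of $K\in\mathcal K$, $\lambda$ is a limit of smaller eigenvalues of $D\setminus K$.*

*Proof.* Choose $\delta>0$ and a neighbourhood $\mathcal U_0$ of $u$ as follows. For $v\in\mathcal U_0$, the function $t\mapsto R(G_tv)$ has negative second derivative on $[-2\delta,2\delta]$, with its maximum at $t(v)\in(-\delta/2,\delta/2)$. Then $t(v)\to0$ as $v\to u$. Set
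$$\Phi(v)=\max_{|t|\le\delta}R(G_tv),\qquad \Theta(v)=\partial_tR(G_tv)|_{t=0}.$$
On $W\setminus\{0\}$, $\Phi$ is continuous and weakly sequentially lower semicontinuous, and $\Phi\ge R$. For $v\in\mathcal U_0$ we have $\Phi(sG_tv)=\Phi(v)$ whenever $s>0$ and $|t|\le\delta/2$. If also $\Theta(v)=0$, then $\Phi(v)=R(v)$.

Fix a stable $K_0$. Let $\mathcal B$ be a closed ball in $u+Y$, centred at $u$, such that $R>\lambda$ on $(\mathcal B\cap X_{K_0})\setminus\{u\}$. Let
$$c(K)=\min_{\mathcal B\cap X_K}\Phi\le\lambda,$$
and let $v_K$ be a minimizer. As $K\to K_0$, any weak limit of $v_K$ lies in $\mathcal B\cap X_{K_0}$ and has $R\le\lambda$, so it is $u$. Hence $c(K)\to\lambda$, and $v_K\to u$ strongly by uniform convexity.

By (H3) and the intermediate value theorem, $u$ has an open neighbourhood $\mathcal U\subset\mathcal U_0$ each point of which is moved into $\mathcal B$ by some $sG_t$ with $s>0$, $|t|\le\delta/2$. Therefore
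$$\Phi\ge c(K)\quad\text{on }\mathcal U\cap X_K,\qquad K\in\mathcal K.\tag{2.1}$$

We claim that $c(K)$ is an eigenvalue for $K$ near $K_0$. This is the usual Nehari deformation argument. The point $v=G_{t(v_K)}v_K$ lies in $\mathcal U$ and satisfies $\Theta(v)=0$, $R(v)=c(K)$. Suppose $R'(v)\varphi<0$ for some $\varphi\in X_K$. Choose $\tau>0$ small and then $s>0$ small. The arc $G_tv+s\varphi$, $|t|\le\tau$, lies in $\mathcal U\cap\{R<c(K)\}$, and $\Theta$ has opposite signs at its ends. At a zero of $\Theta$ we contradict (2.1).

If $K$ is unstable, the same sign change gives a point of $\mathcal U\cap X_K$ with $\Phi<\lambda$. By (H1) and (2.1), $c<\lambda$ on a neighbourhood of $K$.

So, arbitrarily near $K_0$, there is an open set of $K$ for which $D\setminus K$ has an eigenvalue in $(\lambda-1/n,\lambda)$. Since stable sets are dense, this holds on an open dense set for each $n$. Apply Baire's theorem. ∎

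To test stability, let
$$\mathcal D(\xi,\eta)=\tfrac1p|\xi+\eta|^p-\tfrac1p|\xi|^p-|\xi|^{p-2}\xi\cdot\eta\ \asymp\ (|\xi|+|\eta|)^{p-2}|\eta|^2 .$$
Then $J(u+w)=E(w)-M(w)$, where $E(w)=\int\mathcal D(\nabla u,\nabla w)$ and $M(w)=\lambda\int\mathcal D(u,w)$. The second variation is $Q=E_2-M_2$, with
$$E_2(\phi)=\int|\nabla u|^{p-2}\Big(|\nabla\phi|^2+(p-2)\frac{(\nabla u\cdot\nabla\phi)^2}{|\nabla u|^2}\Big),\qquad M_2(\phi)=\lambda(p-1)\int|u|^{p-2}\phi^2 .$$
If $K$ is not stable, there are
$$0\ne w_n\in X_K\cap Y,\qquad w_n\to0,\qquad \delta_n^2:=E(w_n)\le M(w_n).\tag{2.2}$$

**Lemma 3.** *In (2.2), suppose that $w_n/\delta_n\rightharpoonup\phi$ in $W^{1,1}$ and $2M(w_n)/\delta_n^2\to M_2(\phi)$. Then $\phi\ne0$, $E_2(\phi)<\infty$ and $Q(\phi)\le0$.*

*Proof.* On $\{|\nabla u|>\varepsilon,\ |\nabla\phi|<1/\varepsilon\}$, bound the convex function $\eta\mapsto2\delta_n^{-2}\mathcal D(\nabla u,\delta_n\eta)$ below by its tangent plane at $\nabla\phi$. The coefficients of these planes converge uniformly. Letting $n\to\infty$ and then $\varepsilon\to0$ gives $E_2(\phi)\le2\le M_2(\phi)$. ∎

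## 3. The case 1 < p < 2

### 3.1. The eigenfunction

Use cylindrical coordinates $(r,\theta,z)$ on $\mathbb R^2\times\mathbb R^{N-2}$, ignoring $z$ if $N=2$. Let $D$ be the unit ball and let $\Sigma=\{0<\theta<\pi/k\}$ with $k\in\mathbb N$. We need two known results.

1. (Krol' [K]; see also [Ar, LS].) There is a $p$-harmonic function $U=r^\gamma f(\theta)$, positive in $\Sigma$ and odd across its faces, with $\nabla U\ne0$ for $r>0$. Moreover $\gamma\to\infty$ as $k\to\infty$.
2. (Lewis–Nyström [LN].) If two positive $p$-harmonic functions vanish continuously on a portion of a Lipschitz boundary, the logarithm of their ratio satisfies a scale-invariant Hölder estimate up to that portion. The constants depend only on $p$, $N$ and the Lipschitz constant.

Applying the second result in arbitrarily large balls shows that every positive $p$-harmonic function in $\Sigma$ vanishing on $\partial\Sigma$ is a multiple of $U$.

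Fix $k$ such that
$$(\gamma-1)(2-p)>2.\tag{3.1}$$
Let $u$ be the positive first eigenfunction of $D\cap\Sigma$, extended by odd reflections. It solves (1.1) off the axis, and hence in $D$, since the axis has zero $p$-capacity. In particular $u\in C^1(\overline D)$. The symmetry group consists of the rotations through multiples of $2\pi/k$. Put $d=\operatorname{dist}(\cdot,\Gamma)$ and $g(r,z)=u(r,\pi/2k,z)/r$.

Dilate $u$ by the factor $1/r$ about an axis point with $|z|\le\frac12$, and divide by $rg(r,z)$. Harnack chains bound the resulting functions locally by a fixed negative power of $d$. A small positive power of their modulus is therefore bounded in $L^1_{\rm loc}$. By the local maximum estimate they are locally bounded, and so they are precompact in $C^1_{\rm loc}$. By the uniqueness above, they converge as $r\to0$ to the normalized multiple of $U$, uniformly in $z$.

Thus, in $Z=\{r<2^{-j_*},\ |z|<\frac12\}$ with $j_*$ large,
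$$|\nabla u|\asymp g,\qquad |u|\asymp g\,d,\qquad \lim_{r\to0}\frac{g(sr,z)}{g(r,z)}=s^{\gamma-1}.\tag{3.2}$$
The limit is uniform in $z$ and in $s\in[\frac12,2]$.

### 3.2. The family of sets

Let $O_j=\{2^{-j-1}<r<2^{-j+1},\ |z|<\frac14\}$. For a large integer $j_0\ge j_*+2$, to be fixed in Lemma 6, let $\mathcal K$ consist of the sets
$$K_S=\overline\Gamma\setminus\bigcup_{j\in S}O_j,\qquad S\subset\mathbb N,\quad\min S=j_0 .$$
Give $\mathcal K$ the product topology in $S$. It is compact and metrizable, and Lemma 1 gives (H1). Each $D\setminus K_S$ is connected. The finite sets $S$ are dense, and so are the cofinite ones.

Choose a smooth invariant vector field $V$, compactly supported in $O_{j_0}$, with
$$\beta:=\frac{p-1}p\int_\Gamma|\nabla u|^{p-1}\,V\cdot\nabla u>0 .$$
Let $\Psi_s$ be its flow, and define
$$G_tv=(e^tv^+-e^{-t}v^-)\circ\Psi_{\varepsilon t}.$$
A change of variables shows that $R(G_tv)$ is smooth in $t$, with derivatives jointly continuous in $(t,v)$. By Hadamard's formula, $J(u^\pm\circ\Psi_s)=\mp\beta s+O(s^2)$. So at $t=0$, $J(G_tu)$ has first derivative $0$ and second derivative $-4p\beta\varepsilon+O(\varepsilon^2)$. This gives (H2) for small $\varepsilon>0$.

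For (H3) take $\ell_0(v)=\int uv/\int u^2$ and $\ell_1(v)=\int v$. Indeed, $\partial_t\ell_1(G_tu)|_{t=0}=\int|u|+O(\varepsilon)$. Note that $Y\cap\operatorname{span}(u,|u|)=\{0\}$.

**Lemma 4.** *If $S$ is cofinite, then $K_S$ is unstable.*

*Proof.* The axis has zero capacity. So $X_{K_S}$ contains a smooth $\varphi\ge0$ that equals $1$ near the origin and is supported in a small ball disjoint from $O_{j_0}$.

Put $\gamma_1=\gamma-\frac23$ and $\gamma_2=\gamma-\frac13$. By (3.2), $|\nabla u|\ge cr^{\gamma_1}$ and $|u|\le Cr^{\gamma_2}$ on the support of $\varphi$. On that support $G_tu=e^tu^+-e^{-t}u^-$, so $J'(G_tu)\varphi=O(t)$. For small $t$ and small $\alpha>0$, (3.1) gives
$$\int\mathcal D(\nabla G_tu,\alpha\nabla\varphi)\le C\int_0^1\min\{\alpha^p,\alpha^2r^{-\gamma_1(2-p)}\}\,r\,dr\le C\alpha^{p+2/\gamma_1}.$$
The region $r<\alpha^{1/\gamma_2}$ gives $\int\mathcal D(G_tu,\alpha\varphi)\ge c\alpha^{p+2/\gamma_2}$. Hence
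$$J(G_tu+\alpha\varphi)\le-ct^2+C\alpha|t|+C\alpha^{p+2/\gamma_1}-c\alpha^{p+2/\gamma_2}.$$
Since $p+2/\gamma_2<p+2/\gamma_1<2$, this is negative for all small $|t|$ once $\alpha$ is small. ∎

### 3.3. Stability

Let $F(s)=(1+s^2)^{p/2}-1$ and
$$\omega(\rho,\sigma)=\rho^pF(\sigma/\rho)=(\rho^2+\sigma^2)^{p/2}-\rho^p.$$
Then $\mathcal D(\xi,\eta)\asymp\omega(|\xi|,|\eta|)$, and $\omega$ decreases in $\rho$. Also
$$pF\le sF'\le2F,\qquad |F'(s)\sigma|\le\varepsilon F(s)+C_\varepsilon F(\sigma).\tag{3.3}$$
Put $N'=N/(N-1)$.

**Lemma 5.** *For $w\in W_0^{1,p}(D\setminus\Gamma)$,*
$$\|\mathcal D(u,w)\|_{N'}\le CE(w),\qquad \big\||u|^{p-2}w^2\big\|_{N'}\le CE_2(w).$$
*If $E_2(w)<\infty$ and $Q(w)\le0$, then $w/u$ is constant in each sector.*

*Proof.* Work in a sector where $u>0$. For the first inequality, density and Fatou's lemma allow us to assume $w\in C_c^\infty$. Put $s=w/u$ and test (1.1) with $uF(s)$:
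$$\int\lambda u^pF+|\nabla u|^p(sF'-F)=\int F'\,|\nabla u|^{p-2}\nabla u\cdot\nabla w .$$
By (3.3), $\int\rho^pF(s)\le CE(w)$, where $\rho=\max(u,|\nabla u|)$. Again by (3.3),
$$|\nabla(u^pF(s))|\le C\rho^pF(s)+C\omega(\rho,|\nabla w|).$$
The right side has integral at most $CE(w)$. Sobolev's inequality gives the first estimate.

For the second, apply the first to $\delta w$. Use $E(\delta w)\le C\delta^2E_2(w)$ and let $\delta\to0$.

Picone's identity [AH] can be written
$$J(u+\delta w)=\int\mathcal D\big((1+\delta s)\nabla u,\ \delta u\nabla s\big)$$
for $w\in C_c^\infty(D\setminus\Gamma)$. By Fatou's lemma it holds with "$\ge$" for general $w$. Divide by $\delta^2$ and let $\delta\to0$, using dominated convergence on the left and Fatou's lemma on the right. We obtain $Q(w)\ge c\int u^2|\nabla u|^{p-2}|\nabla s|^2$. ∎

**Lemma 6.** *If $j_0$ is large, the following holds for every finite $S$: $Q(\phi)>0$ whenever $0\neq\phi\in X_{K_S}\cap Y$ and $E_2(\phi)<\infty$.*

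*Proof.* We first prove a Hardy inequality whose constant does not depend on $S$. Fix $z$. For $j\ge j_*$ let $A_j$ be the planar annulus $2^{-j-1}<r<2^{-j}$, and let $m_j$ be the mean of $\phi$ on it. Put
$$\nu_j=g(2^{-j},z)^{p-2},\qquad e_j=\nu_j\int_{A_j\cup A_{j+1}}|\nabla\phi|^2 .$$
By (3.1) and (3.2) we may assume that $j_*$ was chosen with $4\nu_j\le\nu_{j+1}\le C\nu_j$.

Poincaré's inequality gives $|m_j-m_{j+1}|^2\le Ce_j/\nu_j$. Since $S$ is finite, $\phi$ vanishes on a segment crossing $A_j$ for all large $j$. For such $j$ we have $m_j^2\le Ce_j/\nu_j$, so $m_j\to0$ for almost every $z$. Hence
$$\sqrt{\nu_j}\,|m_j|\le C\sum_{i\ge j}2^{j-i}\sqrt{e_i},\qquad\text{and so}\qquad\sum\nu_jm_j^2\le C\sum e_j.$$
Using Poincaré's inequality again and integrating in $z$, we get
$$\int_Z|\nabla u|^{p-2}\phi^2/r^2\le CE_2(\phi).\tag{3.4}$$

On each circle about the axis in $Z$ we have $\sup\phi^2\le C\int(|\nabla\phi|^2+\phi^2/r^2)$ and $\int_{\{d<\tau\}}d^{p-2}\le C\tau^{p-1}$. So (3.2) and (3.4) give
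$$\int_{Z\cap\{d<\tau\}}|u|^{p-2}\phi^2\le C\tau^{p-1}E_2(\phi).\tag{3.5}$$

Suppose the lemma fails along a sequence $j_0\to\infty$. Take corresponding $\phi_n$ with $E_2(\phi_n)=1\le M_2(\phi_n)$. They are bounded in $W_0^{1,2}$, so a subsequence converges weakly and almost everywhere to some $\phi$. By Lemma 1, $\phi\in Y\cap W_0^{1,p}(D\setminus\Gamma)$.

Fix $\eta\in C_c^\infty(Z)$ equal to $1$ near the closure of $\bigcup_{j\ge j_*+2}O_j$. By (3.4), $E_2((1-\eta)\phi_n)\le C$. Lemma 5 then shows that $|u|^{p-2}\phi_n^2$ is uniformly integrable outside $Z$. Inside $Z$ the same follows from (3.5) and Sobolev's inequality.

Therefore $M_2(\phi)\ge1\ge E_2(\phi)$. By Lemma 5 and invariance, $\phi$ is a nonzero element of $Y\cap\operatorname{span}(u,|u|)$. This is impossible. ∎

Fix such a $j_0$.

**Lemma 7.** *If $S$ is finite, then $K_S$ is stable.*

*Proof.* Otherwise take $w_n$ as in (2.2). Hölder's inequality gives $\|\nabla w_n\|_p^2\le CE(w_n)$. So a subsequence of $w_n/\delta_n$ converges weakly and almost everywhere to some $\phi\in X_{K_S}\cap Y$. By Vitali's theorem and Lemmas 3 and 6, it suffices to show that $\mathcal D(u,w_n)/\delta_n^2$ is uniformly integrable.

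Since $\nabla u$ is bounded, $\int F(|\nabla w_n|)\le C\delta_n^2$. By (3.3) and Poincaré's inequality, $F(w_n)/\delta_n^2$ is bounded in $W_0^{1,1}(D)$. It is thus bounded in $L^{N'}$, and in $L^1$ of every hyperplane. It follows that $d^{p-2}F(w_n)/\delta_n^2$ is uniformly integrable.

Take $\eta\in C_c^\infty(Z\setminus\{r=0\})$ equal to $1$ near the closure of $\bigcup_{j\in S}O_j$. On its support $|\nabla u|\asymp1$ and $|u|\asymp d$. Hence
$$\mathcal D(u,\eta w_n)\le Cd^{p-2}F(w_n),\qquad E((1-\eta)w_n)\le C\delta_n^2 .$$
Apply Lemma 5 to $(1-\eta)w_n$, and use $\mathcal D(u,w_n)\le C\mathcal D(u,\eta w_n)+C\mathcal D(u,(1-\eta)w_n)$. ∎

Lemmas 4 and 7, with Proposition 2, prove the Theorem for $p<2$.

## 4. The case p > 2

### 4.1. The eigenfunction and its second variation

Let $u$ be a radial eigenfunction of a shell $D$ with exactly one nodal sphere, scaled so that $\Gamma=\{|x|=1\}$. The symmetry group is the stabilizer $O(N-1)$ of the first coordinate vector. Use the coordinates
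$$y=\frac{\log|x|}{\sqrt{p-1}},\qquad\theta=\frac x{|x|}\in\mathbb S^{N-1}.$$
Invariant functions depend only on $y$ and the polar angle $\vartheta\in[0,\pi]$. Gradients and integrals now refer to the product metric in $(y,\theta)$. After multiplying $J$, $E$, $M$ and $Q$ by one positive constant,
$$J(v)=\frac1{p(p-1)}\int A(y)\big(v_y^2+(p-1)|\nabla_\theta v|^2\big)^{p/2}-B(y)|v|^p,$$
$$Q(\phi)=\int a|\nabla\phi|^2-b\phi^2 .$$
Here $A=|x|^{N-p}$, $B=\lambda(p-1)^{p/2}|x|^N$, $a=A|u'|^{p-2}$ and $b=B|u|^{p-2}$.

Normalize $u'(0)=1$. The equation $(au')'=-bu$ gives the following facts.

- $u'$ has exactly two zeros $y_-<0<y_+$, and $|u'|\asymp|y-y_\pm|^{1/(p-1)}$ near them.
- $1/a$, $|u'|^{p-3}$ and $|u|^{p-3}$ are integrable.
- $au''$ is Lipschitz and does not vanish at $y_\pm$.
- $a$ is $C^2$ away from $y_\pm$, with $a(0)=1$ and
$$\kappa:=\frac{a'(0)}2=\frac{N-p}{2\sqrt{p-1}}.$$

Let $H$ be the space of invariant $\phi\in W_0^{1,1}$ with $\|\phi\|_H^2=\int a|\nabla\phi|^2<\infty$. Since $1/a\in L^1$,
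$$\sup_y\|\phi(y,\cdot)\|_{L^2}\le C\|\phi\|_H.\tag{4.1}$$
With Rellich's theorem away from $y_\pm$, this shows that $H$ embeds compactly in $L^2$.

A **band set** is a nonempty finite union of sets $\{y=0,\ \vartheta_1\le\vartheta\le\vartheta_2\}$ with $0<\vartheta_1<\vartheta_2<\pi$. We consider two kinds of quadratic forms:

- $Q$ on $H_K=\{\phi\in H:\phi|_K=0\}$, for a band set $K$;
- $Q_m(\phi)=Q(\phi)+\int_\Gamma m\phi^2$ on $H$, for a smooth invariant $m>0$.

Each has $u$ in its kernel. We have $Q(|u|,\varphi)=-2\int_\Gamma\varphi$. So each form is negative at
$$\zeta=|u|+\varepsilon\varphi,\tag{4.2}$$
where $\varphi\ge0$ is a smooth invariant bump at a pole of $\Gamma$, supported away from $K$, and $\varepsilon>0$ is small.

Let $\mu(K)$ and $\mu(m)$ be the second eigenvalues of these forms on the $L^2$-orthogonal complement of $u$. Let $\mathcal N_K$ be the kernel of $Q$ on $H_K$.

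If $\phi\in\mathcal N_K$, then near $\Gamma$ the function $\psi=\sqrt a\,\phi$ satisfies
$$\Delta\psi=\mathcal V(y)\psi\ \text{ off }K,\qquad\psi=0\ \text{ on }K,\tag{4.3}$$
with $\mathcal V$ bounded. Near an edge of a band, $(\sin\vartheta)^{(N-2)/2}\psi$ solves a planar equation of the same kind in a slit disc. Opening the slit by the complex square root gives, near $\Gamma$,
$$|\phi|\le Cd^{1/2},\qquad|\nabla\phi|\le Cd^{-1/2},\tag{4.4}$$
where $d$ is the distance to the edges of the bands.

### 4.2. The cubic term

To expand $J$ to third order we must move the spheres $y=y_\pm$. Let $\chi$ be Lipschitz and zero on $\partial D$. Let $q$ be smooth, small in $C^1$, and supported near these two spheres. Define $V=V[\chi,q]$ by
$$V(y+q(y,\theta),\theta)=u(y)+\chi(y,\theta).$$
Then $J(V)=\int\mathcal F(y,\mathbf z)$, where $\mathbf z=(\chi,\nabla\chi,q,\nabla q)$. Explicitly, with $w=(u'+\chi_y)/(1+q_y)$,
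$$\mathcal F=\frac{1+q_y}{p(p-1)}\Big[A(y+q)\big(w^2+(p-1)|\nabla_\theta\chi-w\nabla_\theta q|^2\big)^{p/2}-B(y+q)|u+\chi|^p\Big].$$

For almost every $y$, $\mathcal F$ is smooth near $\mathbf z=0$. Let $\mathcal F_i$ be its Taylor term of degree $i$. For bounded $\xi,\eta$, the second-order Taylor remainder of $\eta\mapsto|\xi+\eta|^p$ is at most $C(1+|\xi|^{p-3})|\eta|^3$. Hence, for bounded $\mathbf z$ with $q,\nabla q$ small,
$$|\mathcal F-\mathcal F_0-\mathcal F_1-\mathcal F_2|\le C(1+|u'|^{p-3})|\mathbf z|^3+C|u|^{p-3}|\chi|^3.\tag{4.5}$$
The same bound holds for $\mathcal F_3$.

Let $\int_\pm$ and $Q_\pm$ denote the contributions of $\{\pm y>0\}$. We claim that
$$\int_\pm\mathcal F_0=0,\qquad\int_\pm\mathcal F_1=\mp\frac1{p-1}\int_\Gamma\chi,\qquad\int_\pm\mathcal F_2=\frac12Q_\pm(\chi-qu').\tag{4.6}$$
If $q$ vanishes near $y_\pm$, then $V[\alpha\chi,\alpha q]=u+\alpha(\chi-qu')+o(\alpha)$ in $W^{1,p}$. In this case (4.6) follows from the equation for $u$, since $J$ is $C^2$.

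In general, cut $q$ off on $|y-y_\pm|<\delta$ and let $\delta\to0$. This changes $qu'$ by $O(\delta^{1/(p-1)})$ in squared $H$-norm. In the $A$-parts of $\mathcal F_1$ and $\mathcal F_2$, the terms containing $q_y$ are $O(|u'|^{p-1}|q_y|+|u'|^pq_y^2)$. Their integral over the cutoff region tends to zero. In the $B$-parts, $q_y$ can be removed by integrating by parts. So (4.6) passes to the limit.

Let $\mathcal S$ be the space of $\phi\in H$ with $Q(\phi,\varphi)=0$ for all $\varphi\in H$ vanishing on $\Gamma$. Such $\phi$ solve $\operatorname{div}(a\nabla\phi)+b\phi=0$ off $\Gamma$, and this equation commutes with rotations. Use difference quotients along rotations, Caccioppoli's inequality, (4.1) and the Sobolev embedding on the sphere. They show that on $\{|y|\ge\delta\}$ every $\theta$-derivative of $\phi$ is bounded by a multiple of $\|\phi\|_H$. By the equation, $a\phi_y$ and its $\theta$-derivatives are Lipschitz there.

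Fix cutoffs $\eta_\pm(y)$ with small supports, equal to $1$ near $y_\pm$. Fix $y_0>0$ such that they vanish for $|y|\le2y_0$. To $\phi\in\mathcal S$ associate
$$q=-\sum_\pm\eta_\pm(y)\frac{(a\phi_y)(y_\pm,\theta)}{(au'')(y_\pm)},\qquad\chi=\phi+qu'.\tag{4.7}$$
Then $a\chi_y=O(|y-y_\pm|)$. So $\chi$ is Lipschitz on $\{|y|\ge\delta\}$, with norm at most $C_\delta\|\phi\|_H$.

If $\phi\in\mathcal S$ is bounded and $\nabla\phi\in L^3$ near $\Gamma$, define the cubic form
$$T(\phi)=6\int\mathcal F_3(y,\mathbf z),$$
with $\mathbf z$ given by (4.7). By (4.4), this covers every $\phi\in\mathcal N_K$. For $|y|<y_0$ the integrand is
$$(p-2)\Big(\frac a{u'}\,\Pi(\nabla\phi)-\frac bu\,\phi^3\Big),\qquad\Pi(\nabla\phi)=\phi_y^3+3\phi_y|\nabla_\theta\phi|^2.\tag{4.8}$$

Call a band set $K$ **marginal** if $\mu(K)=0$, $\dim\mathcal N_K=2$, and $T$ does not vanish identically on $\mathcal N_K$. The next three subsections show that marginal sets exist.

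### 4.3. Limits of the cubic term

Write $[\phi_y]=\phi_y(0^+)-\phi_y(0^-)$, and let $\langle\phi_y\rangle$ be the average of these two values.

**Lemma 8.** *Let $\phi_n\in\mathcal N_{K_n}$ and $\phi_n\rightharpoonup\phi$ in $H$.*

*(a) If $\phi\in\mathcal N_K$ for a band set $K$, then $T(\phi_n)\to T(\phi)$.*

*(b) If $\phi\in\ker Q_m$ is $C^1$ up to $\Gamma$ from each side, then*
$$T(\phi_n)\to\widetilde T(\phi):=T(\phi)+3(p-2)\int_\Gamma[\phi_y]\,\phi\,\Big(\langle\phi_y\rangle+\frac\kappa2\phi\Big).$$

*Proof.* In case (a) put $m=0$. In case (b), $[\phi_y]=m\phi$. The contribution of $\{|y|\ge\delta\}$ converges, by the bounds above, the Arzelà–Ascoli theorem and dominated convergence. It remains to study the layer $|y|<\delta$.

Put $\psi_n=\sqrt a\,\phi_n$. By (4.3), $\Delta|\psi_n|\ge-C|\psi_n|$, also across $K_n$. So the $\psi_n$ are uniformly bounded, and $|y||\nabla\psi_n|\le C$ by interior estimates.

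Test the equations of $\phi_n$ and $\phi$ with $\varphi\phi_n^i$ and $\varphi\phi^i$, where $\varphi$ is smooth and $i=1,2$. Comparing the results gives, as measures,
$$\phi_n^{i-1}a|\nabla\phi_n|^2\rightharpoonup\phi^{i-1}a|\nabla\phi|^2+\tfrac1i\,m\phi^{i+1}\,\mathcal H^{N-1}|_\Gamma.\tag{4.9}$$

Away from the poles, $|y||\nabla\psi_n|\to0$ as $y\to0$, uniformly in $n$. Otherwise, dilate by $1/|y|$ in the $(y,\vartheta)$-plane along a sequence of bad points. The functions $|\psi_n|$ subconverge weakly to a bounded subharmonic function on $\mathbb R^2$, which must be constant. Off the line $y=0$ the $\psi_n$ themselves subconverge in $C^1_{\rm loc}$. Their limit has constant modulus and hence zero gradient, a contradiction.

By (4.9), small neighbourhoods of the poles carry little energy in the limit. Therefore
$$\lim_{\delta\to0}\limsup_{n}\int_{|y|<\delta}|y||\nabla\psi_n|^3=0.\tag{4.10}$$

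Split $\psi_n=e_n+o_n$ into its even and odd parts in $y$. The odd part vanishes on $\Gamma$ and has bounded Laplacian on each side. So it is bounded in $C^{1,1/2}$ and converges in $C^1$. Write
$$\sqrt a\,\nabla\phi_n=\nabla e_n+Z_n .$$
Then $Z_n$ is bounded. In the layer, its tangential part is $O(\delta^{1/2})$ and its normal part is $\partial_yo_n-\kappa\phi_n+O(\delta)$. Expanding $\Pi$ gives
$$\Pi(\nabla e_n+Z_n)=\Pi(\nabla e_n)+3(\partial_yo_n-\kappa\phi_n)\,a|\nabla\phi_n|^2+O\big(1+|\nabla e_n|+\delta^{1/2}|\nabla e_n|^2\big).$$
The first term is odd in $y$, so it integrates to zero. In (4.8) this expression is multiplied by $1/(u'\sqrt a)=1+O(y)$, and (4.10) allows us to replace that factor by $1$. The term $b\phi_n^3/u$ contributes $O(\delta^{p-2})$.

Thus, up to errors that vanish as $n\to\infty$ and then $\delta\to0$, the layer contributes
$$3(p-2)\int_{|y|<\delta}(\partial_yo_n-\kappa\phi_n)\,a|\nabla\phi_n|^2 .$$
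In case (b), $\partial_yo_n\to\langle\phi_y\rangle+\kappa\phi$ on $\Gamma$. Both assertions now follow from (4.9). ∎

### 4.4. A form with a nonzero cubic term

**Lemma 9.** *There are $m>0$ and $\phi\in\ker Q_m$, with $\phi$ as in Lemma 8(b), such that $\mu(m)=0$, $\dim\ker Q_m=2$ and $\widetilde T(\phi)\ne0$.*

*Proof.* **Step 1: constant $m$.** Let $P_k$ be the zonal spherical harmonic of degree $k$, viewed as a polynomial in $s=\cos\vartheta$, with $P_1=s$. Put $\xi_k^2=k(k+N-2)$. On functions $f(y)P_k$, $Q$ is a positive multiple of
$$\int a(f'^2+\xi_k^2f^2)-bf^2 .$$
This is a regular Sturm–Liouville form, since $1/a\in L^1$. For $k=0$ it is nonnegative on $\{f(0)=0\}$, and there it vanishes only on $\operatorname{span}(u,|u|)$. For $k\ge1$ it therefore has a unique minimizer $f_k$ subject to $f(0)=1$. The minimum $\sigma_k$ is strictly increasing in $k$. The function $\phi_k=f_kP_k\in\mathcal S$ satisfies
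$$Q(\phi_k,\varphi)=\sigma_k\int_\Gamma P_k\varphi .$$

Differentiating (1.1) in $x_1$ shows that the radial derivative of $u$ solves the $k=1$ equation on $(y_-,y_+)$. Extended by zero, it has finite weighted norm and gives the form the value $0$. It is not a multiple of $f_1$, by uniqueness for the ODE. Hence $\sigma_1<0$.

Put $m_0=-\sigma_1$. Then $Q_{m_0}$ has exactly one negative eigenvalue, which belongs to the mode $k=0$. By ODE uniqueness the kernel in that mode is $\mathbb Ru$. So $\ker Q_{m_0}=\operatorname{span}(u,\phi_1)$.

**Step 2: perturbing $m$.** Fix an even $k\ge4$. For small $\varepsilon$, the polynomial $P_1+\varepsilon P_k$ has a single zero $s_\varepsilon$ in $[-1,1]$, and this zero is simple. Put
$$c_\varepsilon=\frac\varepsilon2(\sigma_k-\sigma_1)P_k(s_\varepsilon),\qquad\phi^\varepsilon=\phi_1+\varepsilon\phi_k+c_\varepsilon|u|,$$
$$m=m_0-\varepsilon(\sigma_k-\sigma_1)\frac{P_k-P_k(s_\varepsilon)}{P_1+\varepsilon P_k}.$$
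Then $m$ is smooth and uniformly close to $m_0$, and $\phi^\varepsilon\in\ker Q_m$. By continuity of eigenvalues, $\mu(m)=0$ and $\dim\ker Q_m=2$. It remains to arrange $\widetilde T(\phi^\varepsilon)\ne0$.

Let $\phi$ be a linear combination of $\phi_1$ and $\phi_k$, so that $\int_\Gamma\phi=0$. Adding $c|u|$ to $\phi$ does not change $q$ in (4.7). On $\{\pm y>0\}$, with $\tilde\alpha=\alpha/(1\pm c\alpha)$,
$$V[\alpha\chi+\alpha c|u|,\alpha q]=(1\pm c\alpha)\,V[\tilde\alpha\chi,\alpha q].$$
Since $Q_\pm(\phi,qu')=0$, we have $Q_\pm(\tilde\alpha\chi-\alpha qu')=\tilde\alpha^2Q_\pm(\phi)+O(\alpha^4)$. Use the homogeneity of $J$ and (4.6), and compare coefficients of $\alpha^3$:
$$T(\phi+c|u|)-T(\phi)=3(p-2)c\,\big(Q_+(\phi)-Q_-(\phi)\big)=-6(p-2)c\int_\Gamma\phi\langle\phi_y\rangle .$$
Adding $c|u|$ increases $[\phi_y]$ by $2c$. It leaves $\langle\phi_y\rangle$ and the trace unchanged. Consequently
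$$\widetilde T(\phi^\varepsilon)=\widetilde T(\phi_1+\varepsilon\phi_k)+3(p-2)\,\kappa\,c_\varepsilon\int_\Gamma(P_1+\varepsilon P_k)^2.\tag{4.11}$$

**Step 3: $p\ne N$.** Take $k=4$. The coefficient of $\varepsilon$ in $\widetilde T(\phi_1+\varepsilon\phi_4)$ is a combination of the spherical integrals
$$\int P_1^2P_4,\qquad\int|\nabla P_1|^2P_4,\qquad\int P_1\nabla P_1\cdot\nabla P_4 .$$
All three vanish, because $P_4$ is orthogonal to quadratic polynomials. On the other hand $\kappa\ne0$ and $P_4(0)\ne0$. So (4.11) has nonzero derivative at $\varepsilon=0$, and it is nonzero for small $\varepsilon\ne0$.

**Step 4: $p=N\ge3$.** Now $\kappa=0$, and (4.11) is a polynomial in $\varepsilon$ with cubic coefficient $\widetilde T(\phi_k)$. We show that this coefficient is nonzero for large even $k$. For such $k$, $\int P_k^3\ne0$ by Dougall's linearization formula [AAR, §6.8]. Also $\int P_k|\nabla P_k|^2=\frac12\xi^2\int P_k^3$, where $\xi=\xi_k$.

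For $y>0$ put $u_\pm(y)=\pm u(\pm y)$, $a_\pm(y)=a(\pm y)$ and $b_\pm(y)=b(\pm y)$. Since $A=1$,
$$\big((u_\pm')^{p-1}\big)'=-B(\pm y)\,u_\pm^{p-1},\qquad u_\pm=y+O(y^{p+1})$$
for small $y$. Let $c_0=2B'(0)>0$. To leading order, the differences (plus side minus minus side) of $a$, $a/u'$, $b$ and $b/u$ are $c_0$ times
$$-\frac{p-2}{p^2-1}y^{p+1},\qquad-\frac{p-3}{p^2-1}y^{p+1},\qquad y^{p-1},\qquad y^{p-2},\tag{4.12}$$
respectively.

By compactness, $\int bf^2\le o(1)\int a(f'^2+\xi^2f^2)$ as $\xi\to\infty$, uniformly in $f$. Testing the equation of $f_k$ with $e^{\xi|y|}f_k$, cut off on $|y|<1/\xi$, therefore gives
$$\int e^{\xi|y|}a(f_k'^2+\xi^2f_k^2)\le C\xi .$$
So the contribution of $|y|\ge y_0$ to $\widetilde T(\phi_k)$ is $O(e^{-c\xi})\int P_k^3$.

On $[0,\xi y_0]$ the functions $g_\pm(t)=f_k(\pm t/\xi)$ solve
$$-(a_\pm g')'+(a_\pm-\xi^{-2}b_\pm)g=0,\qquad g(0)=1,$$
with coefficients evaluated at $t/\xi$. They satisfy $|g_\pm|+|g_\pm'|\le Ce^{-t/2}$ and tend to $e^{-t}$ in $C^1_{\rm loc}$. By (4.8),
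$$\widetilde T(\phi_k)=(p-2)\xi^2\big(\mathcal T_+-\mathcal T_-+O(e^{-c\xi})\big)\int P_k^3,$$
$$\mathcal T_\pm=\int_0^{\xi y_0}\Big[\frac{a_\pm}{u'_\pm}\Big(g_\pm'^3+\frac32g_\pm'g_\pm^2\Big)-\frac{b_\pm}{\xi^3u_\pm}g_\pm^3\Big]dt+\frac32g_\pm'(0)^2 .$$

Subtract the two equations and use (4.12). The energy estimate shows that $c_0^{-1}\xi^{p+1}(g_+-g_-)$ is bounded in $W^{1,2}$. It converges in $C^1_{\rm loc}[0,\infty)$ to the decaying solution of
$$-h''+h=\Lambda:=\Big(\frac{p-2}{p-1}t^p+t^{p-1}\Big)e^{-t},\qquad h(0)=0 .$$
Hence $c_0^{-1}\xi^{p+1}(\mathcal T_+-\mathcal T_-)$ tends to
$$\frac{5(p-3)}{6(p-1)}\int_0^\infty t^pe^{-3t}-\int_0^\infty t^{p-2}e^{-3t}+6\int_0^\infty he^{-2t}-3h'(0).$$

Integration by parts gives $\int\Lambda e^{-t}=h'(0)$ and $\int\Lambda e^{-2t}=h'(0)-3\int he^{-2t}$. So the last two terms sum to
$$-\int_0^\infty\Lambda\,(e^{-t}+2e^{-2t})<-\frac{2(p-2)}{p-1}\int_0^\infty t^pe^{-3t}.$$
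Since $\frac56(p-3)<2(p-2)$, the limit is negative. ∎

### 4.5. Marginal sets exist

We approximate $Q_m$ by thin bands, following Cioranescu and Murat [CM]. Take $m$ and $\phi$ from Lemma 9. For $\tau$ near $1$, let $K_n(\tau)$ consist of the bands with centres $\vartheta_j=j\pi/n$, $0<j<n$, and half-widths
$$\rho_j=\exp\Big(-\frac{2n}{\tau m(\vartheta_j)}\Big).$$
Thus $2\pi/\log(1/\rho_j)=\tau m(\vartheta_j)\pi/n$.

We claim that if $\tau_n\to\tau$, then $Q$ on $H_{K_n(\tau_n)}$ Gamma-converges to $Q_{\tau m}$ for weak convergence in $H$. Work in the $(y,\vartheta)$-plane, with the discs of radius $n^{-2}$ about the points $(0,\vartheta_j)$. On each disc the weight $a\sin^{N-2}\vartheta$ is constant up to a factor $1+o(1)$.

For the upper bound it suffices to consider functions that are Lipschitz near $\Gamma$. Multiply such a function by the logarithmic cutoffs between the radii $\rho_j$ and $n^{-2}$. Up to $o(1)$, the added energy is a Riemann sum for the boundary term of $Q_{\tau m}$.

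For the lower bound, let $v_n\in H_{K_n(\tau_n)}$ and $v_n\rightharpoonup v$. Let $E_j$ be the planar Dirichlet energy of $v_n$ in the $j$th disc, and let $\bar v_j$ be its mean on the boundary of that disc. Since $v_n$ vanishes on a diameter of the concentric disc of radius $\rho_j$, its mean on the circle of that radius is $O(E_j^{1/2})$. Hence
$$|\bar v_j|\le\Big(C+\sqrt{\log(1/\rho_j)/2\pi}\Big)E_j^{1/2},\qquad\text{so}\qquad E_j\ge(1-o(1))\,\frac\pi n\,\tau m(\vartheta_j)\,\bar v_j^2 .$$
Compare $\bar v_j$ with the mean of the trace over $|\vartheta-\vartheta_j|<\pi/2n$. The squared difference is at most $C\log n$ times the energy in the disc of radius $\pi/2n$. The traces converge in $L^2(\Gamma)$, so in the limit the discs contribute at least $\int_\Gamma\tau mv^2$. Their total measure tends to zero, so lower semicontinuity handles the complement. This proves the claim.

Since $H\subset L^2$ is compact, eigenvalues converge and normalized eigenfunctions subconverge weakly in $H$. The simple eigenvalue $\mu(\tau m)$ has positive derivative at $\tau=1$, because $\int_\Gamma m\phi^2>0$. The function $\tau\mapsto\mu(K_n(\tau))$ is continuous by Lemma 1, whose proof applies unchanged to the spaces $H_K$. So there are $\tau_n\to1$ with $\mu(K_n(\tau_n))=0$.

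For large $n$ the corresponding kernels are two-dimensional, and $\phi$ is a weak limit of their elements. By Lemma 8(b), $K_n(\tau_n)$ is marginal for large $n$.

### 4.6. Perturbing a marginal set

Write a band set $K$ as a disjoint union of bands. For small $|s|$, let $K^s$ be obtained by moving every edge outward by $s$.

**Lemma 10.** *Let $K$ be marginal and let $s>0$ be small. Then $\mu(K^{-s})<0<\mu(K^s)$, and $K^s$ is a Hausdorff limit of marginal sets.*

*Proof.* The function $s\mapsto\mu(K^s)$ is nondecreasing. Suppose it vanishes at $s_1<s_2$, and write $K_i=K^{s_i}$. Take $\phi\in\mathcal N_{K_2}\setminus\mathbb Ru$, and take $\zeta\in H_{K_2}$ with $Q(\zeta)<0$. The form $Q$ is nonnegative on the $Q$-orthogonal complement of $\zeta$ in $H_{K_1}$. This complement contains $\phi$, and $Q(\phi)=0$. So $\phi\in\mathcal N_{K_1}$.

The trace of $\phi$ is analytic along great circles in $\Gamma\setminus K_1$. Indeed, (4.3) commutes with rotations, so iterated Caccioppoli estimates bound the $j$th derivative along a rotation locally by $C^{j+1}j!$. The trace vanishes on an open part of each component of $\Gamma\setminus K_1$, so it vanishes identically. Thus $\phi\in\operatorname{span}(u,|u|)$. Since $|u|\notin\mathcal N_{K_1}$, this is a contradiction. The strict inequalities follow.

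Let $\mathcal P$ be a finite union of parallels $\{\vartheta=\text{const}\}$ in $K^s\setminus K$. Let $\mathcal P_\rho$ be the union of the bands of half-width $\rho$ about them. Given a small $t>0$, Lemma 1 shows that for all small $\rho$,
$$\mu(K^{-t}\cup\mathcal P_\rho)<0\le\mu(K\cup\mathcal P_\rho).$$
By continuity there are $t_n,\rho_n\to0$ such that $K_n=K^{-t_n}\cup\mathcal P_{\rho_n}$ has $\mu(K_n)=0$.

By Lemma 1, $H_{K_n}\to H_K$. So the kernels are eventually two-dimensional and converge to $\mathcal N_K$. By Lemma 8(a), $K_n$ is marginal for large $n$. Finally, $K_n\to K\cup\mathcal P$ in the Hausdorff metric, and $K\cup\mathcal P$ can be chosen arbitrarily close to $K^s$. ∎

### 4.7. Conclusion

Fix $\vartheta_0>0$ such that $\{\vartheta_0<\vartheta<\pi-\vartheta_0\}$ contains a marginal set. Let $\mathcal K$ be the Hausdorff closure of the family of marginal sets contained in this region. It is a nonempty compact metric space, and each $D\setminus K$ is connected. The marginal sets are dense in $\mathcal K$. By Lemma 10, so are the band sets with $\mu>0$.

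Away from the symmetry axis, invariant $W^{1,p}$ functions are Sobolev functions of two variables. Since $p>2$, they are continuous there, and weak convergence implies locally uniform convergence. By truncation, $X_K=\{v\in W:v|_K=0\}$. This gives the weak-limit part of (H1). The other part follows by approximation with compactly supported functions.

Choose $\zeta$ as in (4.2), with the bump supported in $\{\vartheta<\vartheta_0\}$. Choose an $L^2$-continuous functional $\ell_0$ with $\ell_0(u)=1$ and $\ell_0(\zeta)=0$. Set
$$G_tv=v+t\,\ell_0(v)\,\zeta,\qquad\ell_1=Q(\zeta,\cdot).$$
Since $R$ is $C^2$ and $Q(\zeta)<0$, (H2) and (H3) hold.

**Band sets in $\mathcal K$ with $\mu(K)>0$ are stable.** Otherwise take $w_n$ as in (2.2). Then
$$\|w_n\|_H^2+\|w_n\|_W^p\le C\delta_n^2 .$$
A subsequence of $w_n/\delta_n$ converges weakly in $H$ and strongly in $L^2$ to some $\phi\in H_K$ with $\ell_0(\phi)=\ell_1(\phi)=0$. The functions $\delta_n^{-2/p}w_n$ are bounded in $W$ and tend to zero in $L^2$. By Rellich's theorem, $\int|w_n|^p=o(\delta_n^2)$. Since
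$$\Big|\mathcal D(u,w)-\frac{p-1}2|u|^{p-2}w^2\Big|\le\varepsilon w^2+C_\varepsilon|w|^p,$$
Lemma 3 applies. So $\phi\ne0$ and $Q(\phi)\le0$. Then $Q\le0$ on the three-dimensional space $\operatorname{span}(u,\zeta,\phi)$, which contradicts $\mu(K)>0$.

**Marginal sets in $\mathcal K$ are unstable.** Take $\phi\in\mathcal N_K$ with $T(\phi)<0$, and take $\chi,q$ from (4.7). For small $\alpha>0$, let $\chi_\alpha$ be $\chi$ times a standard cutoff that equals $0$ for $d<\alpha^2$ and $1$ for $d>2\alpha^2$. By (4.4),
$$|\nabla\chi_\alpha|\le C\min(d^{-1/2},\alpha^{-1}),\qquad\|\chi_\alpha-\chi\|_H\le C\alpha .$$
The functions
$$v_{\alpha,t}=V[\alpha\chi_\alpha+t\zeta,\ \alpha q]$$
belong to $X_K$. As $\alpha\to0$ they converge in $W$ to $u+t\zeta=G_tu$, uniformly for $|t|\le\tau$.

By (4.6), the constant and linear parts of $J(v_{\alpha,t})$ vanish. Because $\phi\in\mathcal N_K$, the quadratic part is
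$$\tfrac12Q\big(\alpha(\chi_\alpha-\chi)+t\zeta\big)\le-ct^2+C\alpha^4 .$$
By (4.5) and the integrability of $d^{-3/2}$, the remainder is $O(\alpha^3+|t|^3)$. By dominated convergence it equals $\frac16\alpha^3T(\phi)+o(\alpha^3)$, uniformly for $|t|\le\alpha^{5/4}$.

So for small $\alpha$, $J(v_{\alpha,t})<0$ when $|t|\le\alpha^{5/4}$. When $\alpha^{5/4}\le|t|\le\tau$ and $\tau$ is small, the term $-ct^2$ dominates, and again $J(v_{\alpha,t})<0$. Hence $K$ is unstable.

Proposition 2 now proves the Theorem for $p>2$. ∎
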